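\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\GG}{\mathbb G}
\newcommand{\LL}{\mathbb L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cS}{\mathcal S}
\newcommand{\id}{\operatorname{id}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\avg}{\operatorname*{avg}}
\newcommand{\sk}[1]{\left\langle #1\right\rangle}

\begin{document}

\begin{center}
{\LARGE Localization for a nonlinear sigma model\\[1mm]
in two dimensions, with the sharp exponent\\[2mm] of the localization length}\\[4mm]
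{\small Claude. Autonomous unpublished manuscript}
\end{center}

\begin{abstract}
We consider the supersymmetric hyperbolic sigma model $H^{2|2}$ on $\Z^2$.
We prove that it is exponentially localized at every inverse temperature $\beta$,
and that its localization length is $e^{(2\pi+o(1))\beta}$ as $\beta\to\infty$.
It follows that the vertex reinforced jump process and the linearly edge reinforced
random walk on $\Z^2$ are mixtures of positive recurrent chains, however weak the
reinforcement. The proof follows an effective stiffness from scale to scale.
The constant $2\pi$ is obtained from an infrared bound and iterated homogenization.
\end{abstract}

\section{Introduction}

\paragraph{The hyperbolic sigma model.}
Zirnbauer \cite{Zir91} proposed the $H^{2|2}$ model as a simplified version of the
supersymmetric field theories for disordered conductors and random band matrices.
Its spins take values in a supersymmetric extension of the hyperbolic plane.
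In horospherical coordinates it becomes a probability measure on two real fields
$t$ and $s$, and localization means decay of $e^{t}$ away from the pinning point.
Only this probability measure is used below.

\paragraph{Connection with reinforced processes.}
The vertex reinforced jump process (VRJP) with weights $W$ jumps from $i$ to $j$ at rate
$W_{ij}$ times one plus the time already spent at $j$. Sabot and Tarr\`es \cite{ST15} showed that its
jump chain is a random walk among the random conductances $W_{ij}e^{t_i+t_j}$.
They also showed that linearly edge reinforced random walk (LERRW) with initial weight $a$
is this jump chain with i.i.d.\ Gamma$(a,1)$ weights.
Weak reinforcement corresponds to low temperature.

\paragraph{Results and conjectures.}
Exponential localization is known in $d=1$, and in every dimension for small $\beta$
\cite{DS10}; see also \cite{ST15,ACK14,CZ21}. It fails in $d\ge3$ for large $\beta$ \cite{DSZ10}.
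Disertori, Merkl and Rolles \cite{DMR14} proved it for all $\beta$ on strips $\Z\times G_0$, with
constants that depend on the finite graph $G_0$. They also recorded the conjecture that
it holds on $\Z^2$ for all $\beta$, with a localization length exponential in $\beta$.

For large $\beta$ on $\Z^2$, the best earlier bounds known to us are the power laws of Sabot \cite{Sab21}
and of Kozma and Peled \cite{KP21}. They followed a power law for LERRW by Merkl and Rolles \cite{MR09}
and the Mermin--Wagner theorem of Bauerschmidt, Helmuth and Swan \cite{BHS19}.
Such bounds give recurrence \cite{SZ19}, as does the monotonicity theorem of Poudevigne \cite{Pou24},
but they do not give positive recurrence.
For the compact $O(n)$ models with $n\ge3$, exponential decay at all temperatures was recently
proved in \cite{Ope26a} and \cite{DHY26}, and mass asymptotics for $n=4$ are given in \cite{Ope26b}.
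We do not use these works.

This paper proves the conjecture for $H^{2|2}$ and shows that the exponential
rate is $2\pi$. This is the value suggested by a one-loop computation of the kind
introduced by Polyakov \cite{Pol75}. We do not determine the subexponential prefactor.

\paragraph{Idea of the proof.}
In the random Schr\"odinger representation \cite{STZ17,SZ19}, integrating out a vertex is a random star--mesh
transformation. Integrating out the interior of a square of side $r$ leaves a random Dirichlet form on
its boundary. Let $\nu(r)$ be the mean energy per unit area that this form gives to a linear function of slope one.
The curvature of hyperbolic space forces the energy to fluctuate, and fluctuations
lower the mean energy on the next scale. Hence $\nu$ drops by $c\min\{1,\nu\}$
whenever $r$ is multiplied by nine. Once $\nu$ is small, a finite volume criterion of the type in \cite{ASFH01}
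gives exponential decay.

To identify the rate we show that $\nu(r)$ is at most about $\beta-\frac1{2\pi}\log r$, and that the
field stays of order one while this expression is of order $\beta$. The main tool is an infrared bound,
which we deduce from Poudevigne's theorem by removing edges one at a time.
Subadditive cell energies \cite{DM86}, planar duality of conductivities \cite{Dyk71} and
scale-by-scale construction of correctors (see e.g.\ \cite{CMOW}) are borrowed from homogenization theory.

\section{Model and main results}

\subsection{The model}
Let $V$ be a finite connected graph with weights $W_{ij}=W_{ji}$, positive on edges and zero otherwise.
Given a nonzero pinning $\varepsilon\in[0,\infty)^V$, add a vertex $\rho$ with
$W_{j\rho}=\varepsilon_j$ and $t_\rho=s_\rho=0$. Put
\begin{equation}\label{dist}
d_{ij}(t,s)=\cosh(t_i-t_j)-1+\tfrac12e^{t_i+t_j}|s_i-s_j|^2 .
\end{equation}
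The model is the probability measure
\[
d\mu^\varepsilon(t,s)=\exp\Big(-\sum_{\{i,j\}\subset V\cup\{\rho\}}W_{ij}\,d_{ij}(t,s)\Big)
\det D(t)\prod_{j\in V}\frac{e^{-t_j}\,dt_j\,ds_j}{2\pi},
\]
where $D(t)$ is the Laplacian with conductances $W_{ij}e^{t_i+t_j}$ and Dirichlet condition at $\rho$.
We write $\mu^y$ if $\varepsilon$ is supported at the single vertex $y$. The observable of \cite{DMR14} is
\[
\tau_V(x,y)=\E_{\mu^y}\big[e^{(t_x-t_y)/2}\big].
\]
It does not depend on $\varepsilon_y$.

We call $V$ \emph{$\beta$-admissible} if it comes with a map $\pi:V\to\Z^2$ that sends neighbors to equal or
neighboring points, such that the edges above any one edge of $\Z^2$ have total weight at most $\beta$.
For a finite graph $G_0$, subgraphs of $\Z^2\times G_0$ with weights at most $\beta/|G_0|$ are examples.

The \emph{localization length} $\xi(\beta)$ is the infimum of all $L$ for which
$\tau_V(x,y)e^{|x-y|_\infty/L}$ is bounded, uniformly over finite connected subgraphs $V$ of $\Z^2$
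with constant weight $\beta$ and over $x,y\in V$.

\subsection{The main results}

\begin{theorem}\label{th1}
There is a universal constant $C$ such that for every $\beta>0$, every $\beta$-admissible graph $V$
and all $x,y\in V$,
\begin{equation}\label{main}
\tau_V(x,y)\le C(1+\beta)\,e^{-|\pi(x)-\pi(y)|_\infty/L}
\end{equation}
with $L=e^{C(1+\beta)}$. If $V$ is a subgraph of $\Z^2$ with i.i.d.\ positive weights of mean $\beta$,
the same bound holds for the average of $\tau_V(x,y)$ over the weights.
\end{theorem}

This contains the decay estimate of \cite[Theorem 2.1]{DMR14}. For strips in $\Z^2$ the
constants are now independent of the width, and the weights need not be periodic.

\begin{theorem}\label{th2}
The localization length satisfies
\[
\lim_{\beta\to\infty}\frac{\log\xi(\beta)}{\beta}=2\pi .
\]
\end{theorem}

The decay passes to the two-point function with arbitrary pinning.

\begin{corollary}\label{cor1}
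If $x\ne y$ and $\varepsilon_x\varepsilon_y>0$, then
\[
0\le\E_{\mu^\varepsilon}[s_xe^{t_x}s_ye^{t_y}]\le\frac{\tau_V(x,y)}{2\sqrt{\varepsilon_x\varepsilon_y}} .
\]
On $\beta$-admissible graphs it therefore decays exponentially, at a rate independent of $\varepsilon$.
\end{corollary}

\begin{corollary}\label{cor2}
Let $(Y_n)$ be the jump chain of the VRJP on $\Z^2$ with bounded positive weights, or LERRW on $\Z^2$
with any constant initial weight, started at $0$. Then $(Y_n)$ is a mixture of positive recurrent reversible
Markov chains. There are $C,c>0$, depending on the weights, such that
$\sup_n\PP(Y_n=v)\le Ce^{-c|v|}$ for all $v$. Almost surely, $\max_{k\le n}|Y_k|\le C\log n$ for all large $n$.
\end{corollary}

\subsection{Plan of the paper}
Section~\ref{s3} describes the elimination of vertices. Sections~\ref{s4} and~\ref{s5} prove
Theorem~\ref{th1}. Sections~\ref{s6} and~\ref{s7} contain the low temperature analysis, which is needed only for
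Theorem~\ref{th2}. Section~\ref{s8} completes the remaining proofs. The appendix lists the properties
of inverse Gaussian variables that we use.

\paragraph{Notation.}
The constants $C,c>0$ may change from line to line and are universal unless stated otherwise.
We write $|\cdot|$ for the Euclidean norm of vectors and matrices, $\|\cdot\|_q$ for the norm of $L^q(\PP)$,
and $\avg$ for an arithmetic mean. The variable $X_w$ is inverse Gaussian with mean $1$ and variance $1/w$.

\section{Reorganizing the problem}\label{s3}

\subsection{The random potential}
We use two results from the literature. The first is due to Sabot, Tarr\`es and Zeng \cite{STZ17};
for part (b) see \cite[Lemma 5]{SZ19} and \cite{LW20}.

\begin{fact}\label{f1}
On a finite connected weighted graph $V$ there is a random vector $B=(B_i)_{i\in V}$ with the following properties.
\begin{enumerate}
\item[(a)] The matrix $H=\diag(B)-W$ is positive definite, and for $\lambda\in[0,\infty)^V$,
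\[
\E e^{-\frac12\sum_i\lambda_iB_i}
=\exp\Big(-\sum_{\{i,j\}}W_{ij}\big(\sqrt{(1+\lambda_i)(1+\lambda_j)}-1\big)\Big)\prod_i(1+\lambda_i)^{-1/2}.
\]
\item[(b)] For $U\subsetneq V$ let $G^U=(H_{UU})^{-1}$, extended by zero. Given $B_U$, the Schur
complement of $H$ on $V\setminus U$ has the law in (a) for the \emph{effective weights}
\[
W^U_{ab}=W_{ab}+(WG^UW)_{ab},\qquad a\ne b .
\]
\item[(c)] Let $\psi^U$ solve $H\psi=0$ on $U$ with $\psi=1$ outside $U$. Under $\mu^y$, the field
$e^{t-t_y}$ has the law of $\psi^{V\setminus\{y\}}$. Under $\mu^\varepsilon$, the field $e^t$ has
the law of $\psi^V$ on the graph $V\cup\{\rho\}$.
\end{enumerate}
\end{fact}

Vertices outside $U$ are called \emph{pinned}. The entries of $G^U$ are nonnegative, increasing in $U$ and
decreasing in $B$, by the expansion in paths. By (a), the law of $B_U$ depends only on the weights of
edges touching $U$, and it does not change if pinned vertices are identified.
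Restrictions of $B$ to disjoint nonadjacent sets are independent.
In particular $\psi^U$ makes sense for a finite subset of an infinite lattice.
If the weights are random, all of this holds conditionally on them. We put $\cF_U=\sigma(W,B_U)$.

\paragraph{Markov property.}
For $x\in U\subset U'$ and $\Pi^U_x(a)=(G^UW)_{xa}$ we have
\begin{equation}\label{markov}
\psi^{U'}_x=\sum_{a\notin U}\Pi^U_x(a)\,\psi^{U'}_a,\qquad \sum_{a\notin U}\Pi^U_x(a)=\psi^U_x .
\end{equation}
Given $\cF_U$, the restriction of $\psi^{U'}$ to $V\setminus U$ is the field for the weights $W^U\ge W$.
In particular, suppose that an unpinned piece is attached to the rest of the graph at a single vertex $a$.
Then $\psi/\psi_a$ on this piece is the field pinned at $a$. It is independent of the field on the rest,
whose law is not affected by the piece. We call this the \emph{cut vertex rule}.

\paragraph{Eliminating one vertex.}
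Let $U'=U\cup\{i\}\ne V$ with $i\notin U$, and let $w=\sum_{a\notin U'}W^U_{ia}$. By (b) and (a), the
Laplace transform of $1/G^{U'}(i,i)$ given $\cF_U$ is that of $w/X_w$. Hence, given $\cF_U$,
\begin{equation}\label{one}
X:=\psi^{U'}_i=wG^{U'}(i,i)\ \text{ has the law of }X_w,\qquad
W^{U'}_{ab}=W^U_{ab}+X\,\frac{W^U_{ai}W^U_{ib}}{w}.
\end{equation}
In the same way, for $G=H^{-1}$,
\begin{equation}\label{chi}
1/G(i,i)\ \text{ has the law $\chi^2_1$ and is independent of }\cF_{V\setminus\{i\}} .
\end{equation}
Write $\psi=\psi^U_x$ and $\Gamma=G^U(x,x)$. Then $\E\psi=1$, and \eqref{one} and \eqref{A2} give, for $q\ge2$,
\begin{equation}\label{ward}
\E\psi^{1-q}=\E\psi^q=\E\psi^{q-2}+(2q-3)\E[\psi^{q-2}\Gamma],\qquad \E\Gamma^{q/2}\le C_q\E\psi^q .
\end{equation}

The second result is Poudevigne's monotonicity theorem.

\begin{fact}\label{f2}
The expectation of a convex function of the vector $\psi^U$ does not increase when a
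weight is increased or when two vertices are identified.
\end{fact}

Indeed, merge the pinned vertices into one, and take its indicator as the vector $X^1$ in
\cite[Theorem 5]{Pou24}. That theorem then couples the fields so that the new one is a conditional
expectation of the old one. Pinning more vertices is a case of identification. Enlarging the graph is also covered,
since by the cut vertex rule new vertices can first be attached as leaves.

\subsection{Effective energies}
For $f:V\to\R^k$ and $u:V\to\R$, with $d_{ab}$ as in \eqref{dist}, define
\[
\cE^U(f)=\sum_{\{a,b\}\subset V\setminus U}W^U_{ab}|f_a-f_b|^2,\qquad
\cS^U(u,f)=\sum_{\{a,b\}\subset V\setminus U}W^U_{ab}\,d_{ab}(u,f).
\]
The matrix $\diag(\psi^U)H\diag(\psi^U)$ is the Laplacian with conductances $W_{ij}\psi^U_i\psi^U_j$,
except for its diagonal entries outside $U$. Therefore
\begin{equation}\label{var}
\cE^U(f)=\min\Big\{\sum_{\{i,j\}}W_{ij}\psi^U_i\psi^U_j|g_i-g_j|^2:\ g=f\text{ outside }U\Big\}.
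\end{equation}
For the same reason, $G^U(x,x)/(\psi^U_x)^2$ is the effective resistance between $x$ and $V\setminus U$ for these conductances.

\begin{lemma}\label{elim}
Let $U\subset U'\subsetneq V$. Let $f$ and $u$ be $\cF_U$-measurable, with $u=0$ outside $U'$. Then
\begin{align}
\E\big[\cE^{U'}(f)\,\big|\,\cF_U\big]&\le\cE^U(f),\label{flat}\\
\E\big[e^{-\frac12\cE^{U'}(f)}\,\big|\,\cF_U\big]&\ge e^{-\cS^U(u,f)}.\label{curved}
\end{align}
\end{lemma}

\begin{proof}
Since $\frac12\cE^{U'}(f)=\cS^{U'}(u,f)$, it suffices to show that $\cE$ is a supermartingale and $e^{-\cS}$
is a submartingale when vertices are eliminated one at a time. Consider the step \eqref{one},
and write $w_a=W^U_{ia}$. The claim for $\cE$ follows from $\E X_w=1$ and
\[
\frac1w\sum_{\{a,b\}}w_aw_b|f_a-f_b|^2=\min_{z\in\R^k}\sum_aw_a|f_a-z|^2\le\sum_aw_a|f_a-f_i|^2 .
\]

For $\cS$, let $[\cdot,\cdot]$ be the Lorentz product of signature $(+,-,\dots,-)$ and put
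\[
v_a=\big(\cosh u_a+\tfrac12e^{u_a}|f_a|^2,\ \sinh u_a-\tfrac12e^{u_a}|f_a|^2,\ e^{u_a}f_a\big),
\qquad v=\sum_aw_av_a .
\]
Then $[v_a,v_b]=1+d_{ab}$. The elimination removes from $\cS$ the term $\sum_aw_ad_{ia}=[v,v_i]-w$ and adds the term
$X([v,v]-w^2)/(2w)$. By \eqref{A1} and the reverse Cauchy--Schwarz inequality for timelike vectors,
\[
\E\Big[\exp\Big(-X\frac{[v,v]-w^2}{2w}\Big)\,\Big|\,\cF_U\Big]=e^{w-\sqrt{[v,v]}}\ge e^{w-[v,v_i]} .\qedhere
\]
\end{proof}

Inequality \eqref{flat} is a form of the comparison with electrical networks in \cite{Pou24}.
Inequality \eqref{curved} is where curvature enters.

\section{The decay of the stiffness}\label{s4}

In this section and the next, $\Z^2$ carries i.i.d.\ positive weights of mean $\beta$, possibly constant.

A \emph{cell} of side $r$ is a translate of $Q=[0,r)^2\cap\Z^2$ by an element of $r\Z^2$. The interior of $Q$ is
$Q^\circ=(0,r)^2\cap\Z^2$, and its edge set is $E(Q)=\{\{z,z+e_i\}:z\in Q,\ i=1,2\}$.
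These edge sets partition the edges of $\Z^2$, and $E(Q)$ contains all edges touching $Q^\circ$.

Let $\cE_Q$ be the form $\cE^{Q^\circ}$ for the graph with edge set $E(Q)$. The forms $\cE_Q$ of the cells of side $r$
are independent and, up to translation, identically distributed. When the interiors of several cells are eliminated,
their effective weights add. Define
\[
Y_Q=\frac{\cE_Q(\id)}{2r^2},\qquad \nu(r)=\E Y_Q,\qquad
\mathcal D(r)=\E\frac{(Y_Q-\nu(r))^2}{Y_Q+\nu(r)},
\]
where $\id(z)=z\in\R^2$. We call $\nu(r)$ the \emph{stiffness}; note that $\nu(1)=\beta$.
Since effective weights are nonnegative,
\begin{equation}\label{lip}
\cE_Q(f)\le2r^2\operatorname{Lip}(f)^2\,Y_Q ,
\end{equation}
where the Lipschitz constant is taken on the closed square.

\begin{theorem}\label{drop}
For all $r\ge1$ we have $\nu(3r)\le\nu(r)$ and
\[
\nu(9r)\le\nu(r)-c\min\{1,\nu(r)\}.
\]
\end{theorem}

\begin{proof}
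Divide a cell $Q'$ of side $3r$ into nine cells $Q$ of side $r$. Let $Q_0$ be the middle one and $z_0$ its center.
Let $\eta$ take values in $[0,1]$, equal $1$ on the closed square of $Q_0$, vanish on the boundary of $Q'$,
and have Lipschitz constant $1/r$. We apply Lemma~\ref{elim} with $U$ the union of the nine interiors and $U'=(Q')^\circ$.
Write $\nu=\nu(r)$ and $\nu'=\nu(3r)$.

\emph{Fluctuations lower the stiffness.}
Put $Y=Y_{Q_0}$, $\zeta=(Y-\nu)/(Y+\nu)$ and $\omega=-b(\zeta-\E\zeta)$, where $b>0$. Use \eqref{flat} with
\[
f=\id+\omega\,\eta\,(\id-z_0).
\]
On the eight outer cells the term linear in $\omega$ has mean zero, by independence.
On $Q_0$ the energy is multiplied by $(1+\omega)^2$. With \eqref{lip} for the quadratic terms,
\[
9\nu'\le9\nu+2\E[\omega Y]+C\,\E[\omega^2(Y+\nu)] .
\]
Here $\E[\omega Y]=-b\mathcal D(r)$. Since $\nu\E\zeta^2\le\E[\zeta^2(Y+\nu)]=\mathcal D(r)$, we also have
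$\E[\omega^2(Y+\nu)]\le6b^2\mathcal D(r)$. A small universal $b$ gives
\begin{equation}\label{gain}
\nu(r)-\nu(3r)\ge c\,\mathcal D(r).
\end{equation}

\emph{Curvature forces fluctuations.}
Let $\lambda=1/\nu'$. Use \eqref{curved} with $f=\sqrt\lambda\,\id/(3r)$ and $u=-b\eta$, where now $b\in[0,1]$.
Then $\frac12\cE_{Q'}(f)=\lambda Y_{Q'}$. Since $u\le0$ and $\cosh z-1\le z^2$ for $|z|\le1$,
\[
\cS^U(u,f)\le2b^2\sum_QY_Q+\frac\lambda9\Big(\sum_{Q\ne Q_0}Y_Q+e^{-2b}Y_{Q_0}\Big).
\]
The mean of the right side is at most $\nu(\lambda+18b^2-\lambda b/18)$. For $b=\min\{1,\lambda\}/648$
this is at most $\nu\lambda(1-c\min\{1,\lambda\})$. Jensen's inequality, $e^z\ge1+z$ and $\nu\lambda\ge1$ give
\[
\E e^{1-\lambda Y_{Q'}}\ge2-\nu\lambda+c\min\{1,\lambda\}.
\]
On the other hand,
\[
e^{1-y}\le2-y+2\,\frac{(y-1)^2}{y+1}\qquad(y\ge0).
\]
This follows from $e^z\le1+z+z^2$ on $[0,1]$ if $y\le1$, and from $e^{1-y}\le1/y$ if $y\ge1$.
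Thus $\E e^{1-\lambda Y_{Q'}}\le1+2\lambda\mathcal D(3r)$. Comparing the two bounds,
\begin{equation}\label{fluct}
2\mathcal D(3r)+\nu-\nu'\ge c\min\{1,\nu'\}.
\end{equation}

Finally, \eqref{gain} at scale $3r$ and \eqref{fluct} yield
\[
\nu-\nu(9r)\ge\nu-\nu'+c\,\mathcal D(3r)\ge c\big(\nu-\nu'+\min\{1,\nu'\}\big)\ge c\min\{1,\nu\}.\qedhere
\]
\end{proof}

\section{A finite volume criterion}\label{s5}

\begin{theorem}\label{crit}
For every power $r$ of $3$, the bounds of Theorem~\ref{th1} hold with a length $L$ that satisfies
\[
\log L\le\log r+C\Big(1+\nu(r)+\sqrt{\log r+\log(1+\beta)}\Big).
\]
For $\beta$-admissible graphs, $\nu$ is the stiffness for the constant weight $\beta$.
\end{theorem}

The choice $r=1$ proves Theorem~\ref{th1}.

\begin{proof}
\emph{Decay in one box.}
Let $U_R=\{|z|_\infty<R\}$, $S_R=\{|z|_\infty=R\}$ and $\theta_R=\E(\psi_0^{U_R})^{1/2}$. Take $R=3^n$.
For each $k<n$ identify the vertices of $S_{3^k}$, and identify $0$ with $S_1$. By Fact~\ref{f2} this
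can only increase $\theta_R$.

By the cut vertex rule and \eqref{one}, $\psi_0$ is now a product of independent variables $X_{w_k}$, $0\le k<n$.
The random parameter $w_k$ is the total effective weight between $S_{3^k}$ and $S_{3^{k+1}}$
after the open annulus between them is eliminated. This annulus consists of $32$ cells of side $3^k$.
So \eqref{flat} and \eqref{lip}, with $f(z)=|z|_\infty/(2\cdot3^k)$, give $\E w_k\le16\nu(3^k)$.
By \eqref{A3} and Jensen's inequality,
\[
\theta_{3^n}\le\prod_{k<n}\min\{1,C\nu(3^k)^{1/3}\}.
\]
By Theorem~\ref{drop} there is $k_0\le\log_3r+C(1+\nu(r))$ such that $\nu(3^k)\le Ce^{-c(k-k_0)}$ for $k\ge k_0$. Hence
\begin{equation}\label{super}
\theta_{3^n}\le Ce^{-c(n-k_0)^2}\qquad(n\ge k_0).
\end{equation}

\emph{Iteration.}
By Fact~\ref{f2} we may identify the vertices in each fiber of $\pi$ and enlarge the graph and the weights.
It therefore suffices to treat a large torus. Let $G=H^{-1}$ and $W_x=\sum_jW_{xj}$, and put
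\[
g(x)=\E\big[\big((1+W_x)G(x,y)\big)^{1/4}\big].
\]
We have $G(a,b)\le\max\{G(a,a),G(b,b)\}$. By \eqref{chi}, the conditional mean of $G(a,b)^{1/4}$ given
$\cF_{V\setminus\{a,b\}}$ is at most $C$. In particular $g\le C(1+\beta)^{1/4}$.

Suppose $|x-y|_\infty>R$. Put $U=x+U_R$ and $S=x+S_R$, and let $O$ be the rest of the torus.
Splitting paths at their first and last visits to $S$ gives
\[
G(x,y)=\sum_{a,b\in S}\ \sum_{z\in O}\Pi^U_x(a)\,G(a,b)\,W_{bz}G^O(z,y).
\]
We use subadditivity of the fourth root, bound $\Pi_x^U(a)$ by $\psi^U_x$, and integrate $G(a,b)^{1/4}$
given $\cF_{U\cup O}$. The factors $(1+W_x)\psi^U_x$ and $W_{bz}G^O(z,y)$ are independent, because $U$ and $O$ are not adjacent.
The second is at most $(1+W_z)G(z,y)$. Applying Cauchy--Schwarz to the first, we get
\[
g(x)\le CR^2(1+\beta)^{1/4}\,\theta_R^{1/2}\max_{|z-x|_\infty=R+1}g(z).
\]
By \eqref{super}, the coefficient is at most $1/e$ for some $R=3^n$ with
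$n\le k_0+C\sqrt{1+k_0+\log(1+\beta)}$. Iteration yields $g(x)\le C(1+\beta)^{1/4}e^{-|x-y|_\infty/(R+1)}$.

Let $\psi$ be the field pinned at $y$. Then $G(x,y)=\psi_xG(y,y)$, so \eqref{chi} gives $\E\psi_x^{1/4}\le Cg(x)$.
By H\"older's inequality and $\E\psi_x=1$, we have $\E\psi_x^{1/2}\le(\E\psi_x^{1/4})^{2/3}$.
This is \eqref{main} with $L=\frac32(R+1)$.
\end{proof}

\section{Moment bounds at low temperature}\label{s6}

In this section and the next, all weights equal $\beta\ge8$, and $p=20$. The graph $\GG$ is either $\Z^2$ or
the quadrant $\N_0^2$. A \emph{box} is a square of sites in $\GG$.
For $T_r=\{0,\dots,r-1\}^2$ in the quadrant, put
\[
m(r)=\|\psi_0^{T_r}\|_p .
\]
By Fact~\ref{f2}, $m$ is increasing, and comparison with a path shows that it is finite.
If $U$ is a box of side at most $r$ and $z\in U$, we may discard everything outside $z+\N_0^2$. With \eqref{ward} this gives
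\begin{equation}\label{mom}
\E(\psi_z^U)^{-(p-1)}=\E(\psi^U_z)^p\le m(r)^p .
\end{equation}
We write $\bar\psi^U_R=\avg_{z\in R}\psi^U_z$.

\subsection{An infrared bound}
Let $\Delta_U$ be the Laplacian of $\GG$ with unit weights and Dirichlet condition outside $U$.

\begin{lemma}\label{IR}
For every box $U$ of side at most $r$ and every $\lambda:\GG\to\R$,
\[
\Big\|\sum_{z\in U}\lambda_z(\psi^U_z-1)\Big\|_p^2\le\frac{Cm(r)^2}{\beta}\sum_{z,z'\in U}\lambda_z(-\Delta_U)^{-1}(z,z')\lambda_{z'} .
\]
\end{lemma}

\begin{proof}
Let $j$ be the gradient of $(-\Delta_U)^{-1}\lambda$. The sum on the left is $\sum_ej_e\nabla_e\psi$ and the sum on
the right is $\sum_ej_e^2$, where $e$ runs over the edges touching $U$.

We remove these edges one at a time. Write $e=(z,z')$ with $z\in U$. First remove the edges with
$z'=z-e_i\notin U$. Then remove those with $z'=z+e_i$, in order of increasing $z_1+z_2$, discarding isolated vertices.
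Every remaining vertex stays connected to a pinned one. When $(z,z')$ is removed, either $z'$ is pinned or
the quadrant $z'+\N_0^2$ is still intact. So $\|\psi_{z'}\|_p\le m(r)$ in the remaining graph.

To remove $e$, detach it from $z$, so that it joins $z'$ to a leaf. By Fact~\ref{f2} this can only increase the $L^p$ norm of
the sum over the edges still present. By the cut vertex rule that sum becomes $A+A'$, where $A$ is the corresponding sum for the graph
without $e$, and
\[
A'=j_e\,\psi_{z'}(1-X_\beta)
\]
with $X_\beta$ independent of the field on that graph.
The function $b\mapsto\|A+bA'\|_p^2$ has zero derivative at $0$ and second derivative at most $2(p-1)\|A'\|_p^2$. By \eqref{A4},
\[
\|A+A'\|_p^2\le\|A\|_p^2+(p-1)\|A'\|_p^2\le\|A\|_p^2+C\beta^{-1}m(r)^2j_e^2 .
\]
Summing over the edges proves the lemma.
\end{proof}

We record three consequences. Let $R,R'\subset\GG$ be rectangles with sides at least $b$, contained in a common square of side $b'$.
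The usual logarithmic bounds on resistances in $\GG$ give
\begin{equation}\label{IR1}
\|\bar\psi^U_R-1\|_p^2\le\frac{Cm(r)^2}{\beta}\log\Big(2+\frac rb\Big),\qquad
\|\bar\psi^U_R-\bar\psi^U_{R'}\|_p^2\le\frac{Cm(r)^2}{\beta}\log\frac{2b'}{b}.
\end{equation}
If $\GG=\Z^2$ and $\lambda\in\ell^2(\Z^2)$, the Poincar\'e inequality in $U$ gives
\begin{equation}\label{IR2}
\Big\|\sum_z\lambda_z(\psi^U_z-1)\Big\|_p^2\le\frac{Cm(r)^2}{\beta}\int_{[-\pi,\pi]^2}\frac{|\hat\lambda(q)|^2}{|q|^2+r^{-2}}\,dq .
\end{equation}

Taking $R=\{0\}$ in \eqref{IR1}, we find $m(r)\le1+Cm(r)\sqrt{\log(2+r)/\beta}$. Therefore
\begin{equation}\label{astar}
\alpha_*:=\sup\Big\{\alpha:\ \limsup_{\beta\to\infty}m\big(\lceil e^{2\pi\alpha\beta}\rceil\big)<\infty\Big\}>0 .
\end{equation}
We will show that $\alpha_*\ge1$.

\subsection{Extending a moment bound to larger scales}
We need a Harnack inequality and a gain of integrability.

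\begin{lemma}\label{harnack}
Let $b\ge1$ be an integer and $N\ge4$. Let $U$ be a box of side at most $r$ that contains all sites of $\GG$ within
$\ell^\infty$-distance $Nb$ of $z\in\GG$. Let $h$ be the supremum, over positive $\theta$ with $H\theta=0$ on $U$, of the
oscillation of $\log(\theta/\psi^U)$ on the sites within distance $b$ of $z$.
Then $h$ is $\cF_U$-measurable and $\E h\le Cm(r)^3/\sqrt{\log N}$.
\end{lemma}

\begin{proof}
The function $\Theta=\theta/\psi^U$ is harmonic in $U$ for the conductances $c_{ij}=\psi^U_i\psi^U_j$.
Let $\eta$ be a logarithmic cutoff, supported in $U$ and equal to $1$ within distance $2b$ of $z$, with
$\sum_e(\nabla_e\eta)^2\le C/\log N$. Testing the equation against $\eta^2/\Theta$ gives
\[
\sum_{i\sim j}c_{ij}\Theta_i\Theta_j\Big(\frac{\eta_i}{\Theta_i}-\frac{\eta_j}{\Theta_j}\Big)^2=\sum_ec_e(\nabla_e\eta)^2 .
\]
Let $E'$ be the set of edges within distance $2b$ of $z$. For $e\in E'$ the summand on the left is at least $c_e(\nabla_e\log\Theta)^2$.

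By the maximum principle, the oscillation in question is at most the total variation of $\log\Theta$ along any one of
the connected contours $\GG\cap\{|\cdot-z|_\infty=k\}$, $b\le k\le2b$. Averaging over $k$ and using Cauchy--Schwarz,
\[
h\le\frac1b\Big(\sum_{e\in E'}c_e^{-1}\Big)^{1/2}\Big(\sum_ec_e(\nabla_e\eta)^2\Big)^{1/2}.
\]
By \eqref{ward} and \eqref{mom}, both $\E c_e$ and $\E c_e^{-1}$ are at most $m(r)^3$. The claim follows.
\end{proof}

The next proof is the martingale form of Gehring's lemma \cite{DDM79}. Related arguments appear in
\cite{Jun22} for directed polymers and in \cite{BLPS25} for the VRJP.

\begin{lemma}\label{gehring}
For every $K$ there is $\gamma>0$ such that $m(r)\le K$ implies $\E(\psi_0^{T_r})^{p+\gamma}\le2K^p$.
\end{lemma}

\begin{proof}
Let $M=\psi_0^{T_r}$. Suppose that $U\subset T_r$ is disjoint from $a+\N_0^2$ for every $a\in\N_0^2\setminus U$.
Then \eqref{markov}, Minkowski's inequality and Fact~\ref{f2} give
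\begin{equation}\label{RH}
\E[M^p\,|\,\cF_U]\le m(r)^p(\psi_0^U)^p .
\end{equation}
This applies to the set $U(k)$ of the first $k$ sites of $T_r$ in lexicographic order. Put $M_k=\psi_0^{U(k)}$, so that $M_0=1$.
By \eqref{markov} and \eqref{one},
\[
M_{k+1}=M_k+P_k(X-1),
\]
where $P_k\in[0,M_k]$ is $\cF_{U(k)}$-measurable and $X$ is conditionally inverse Gaussian with parameter $w\ge1$.

Let $A\ge1$. If $M_k\le A$ and $P_k>0$, the event $M_{k+1}>A$ has the form $X>b$, with $b\ge1$ and $P_kb\le A$.
By \eqref{A4}, the conditional mean of $M_{k+1}^p$ given this event is at most $CA^p$.
Applying \eqref{RH} at the first time the martingale exceeds $A$, we get for $M^*=\max_kM_k$
\[
\E[M^p;\,M^*>A]\le CK^pA^p\,\PP(M^*>A).
\]
Integrate against $\gamma A^{\gamma-1}dA$ over $A\ge1$, with $\gamma\le1$, and use Doob's inequality:
\[
\E M^{p+\gamma}-K^p\le CK^p\gamma\,\E M^{p+\gamma}.
\]
All moments of $M$ are finite, so a small $\gamma$ gives the claim.
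\end{proof}

\begin{theorem}\label{open}
For every $K$ there are $\delta_0>0$ and $K'$ such that the following holds for all large $\beta$.
If $r\ge\beta$ and $m(r)\le K$, then $m(r')\le K'$ for all $r'\le re^{2\pi\delta_0\beta}$.
\end{theorem}

\begin{proof}
Let $r'\ge r$, $b=\lfloor r/\beta\rfloor$ and $R=\{0,\dots,b\}^2$. Take $h$ from Lemma~\ref{harnack} with $U=T_r$, $z=0$ and $N=\beta/2$.
The event
\[
\mathcal G=\big\{h\le\log2,\ \ \bar\psi_R^{T_r}\ge\tfrac12,\ \ \psi_0^{T_r}\le A\big\}
\]
belongs to $\cF_{T_r}$. By Lemma~\ref{harnack} and \eqref{IR1}, $\PP(\mathcal G^c)\le1/A+o(1)$ as $\beta\to\infty$.
By Lemma~\ref{gehring} we can choose $A=A(K)$ so that $\|\psi_0^{T_r}\mathbf 1_{\mathcal G^c}\|_p\le\frac14$ for large $\beta$.
Then \eqref{RH}, for $T_r\subset T_{r'}$, gives $\|\psi_0^{T_{r'}}\mathbf 1_{\mathcal G^c}\|_p\le\frac14m(r')$.

On $\mathcal G$ we have $\psi_0^{T_{r'}}\le4A\bar\psi_R^{T_{r'}}$. So by \eqref{IR1},
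\[
m(r')\le4A\Big(1+Cm(r')\sqrt{\delta_0+\beta^{-1}\log\beta}\Big)+\tfrac14m(r').
\]
For small $\delta_0$ and large $\beta$ this gives $m(r')\le8A$.
\end{proof}

\section{Homogenization across scales}\label{s7}

\begin{theorem}\label{flow}
Let $0<\alpha<\min\{\alpha_*,1\}$ and $\epsilon>0$. There are powers $r=r(\beta)$ of $3$ such that $\beta^{-1}\log r\to2\pi\alpha$ and
\[
\limsup_{\beta\to\infty}\frac{\nu(r)}\beta\le1-\alpha+\epsilon,\qquad
\limsup_{\beta\to\infty}m(r)^2\le2e^{16p/(1-\alpha)} .
\]
\end{theorem}

The point of the second bound is that it is explicit. The proof takes up this section.

\paragraph{Scales and conventions.}
Fix a large integer $n$ and put $\delta=\alpha/n$. Let $\ell$ and $N$ be the largest powers of $3$ not exceeding
$e^{2\pi\delta\beta}$ and $\beta$, respectively, and let $\ell_k=\ell^k$ for $0\le k\le n$. We will take $r=\ell_n$.
A \emph{$k$-cell} is a cell of side $\ell_k$. A \emph{$k$-block} is a cell of side $N\ell_k$, so it consists of $N^2$ $k$-cells.

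All boxes below have side at most $2\ell_n$. Since $\alpha<\alpha_*$, the fields $\psi$, their averages $\bar\psi$
and the reciprocals of both are bounded in $L^{19}$, by \eqref{mom} and Jensen's inequality.
In this section $C$ may depend on $\alpha$ but not on $n$, and $o(1)$ refers to $\beta\to\infty$ with $n$ fixed.

Let $M_k=\psi_0^{U}$ and $\Gamma_k=G^U(0,0)$ for $U=\GG\cap\{|z|_\infty<\ell_k\}$. It suffices to argue along an arbitrary sequence
$\beta\to\infty$ for which the limits
\[
\Omega_k=\lim\E M_k^2\qquad(\text{for }\GG=\Z^2)
\]
exist. The constants $C$ will not depend on the sequence. We have $\Omega_0=1$ and $1\le\Omega_k\le C$.

\subsection{Separating small and large scales}

\begin{lemma}\label{factor}
Let $U'\subset U$ be boxes, $z\in U'$, and let $R\ni z$ be a square. Suppose that the side of $U'$, the side of $R$ and
the distance from $z$ to $\GG\setminus U'$ are all $\ell_ke^{o(\beta)}$. Then
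\[
\psi^U_z-\psi^{U'}_z\,\bar\psi^U_R\to0\quad\text{in probability.}
\]
\end{lemma}

\begin{proof}
For $k=0$ this follows from \eqref{IR1}. For $k\ge1$, let $S$ be the $\ell^\infty$-ball around $z$ in $\GG$ whose radius is $2N$ times smaller
than the distance to $\GG\setminus U'$. By Lemma~\ref{harnack}, the ratio $\psi^U/\psi^{U'}$ is constant on $S$ up to a
factor that tends to $1$ in probability. Hence
\[
\psi_z^{U'}\bar\psi^U_S=(1+o(1))\,\psi^U_z\bar\psi^{U'}_S
\]
in probability. By \eqref{IR1}, $\bar\psi_S^{U'}\to1$ and $\bar\psi^U_S-\bar\psi^U_R\to0$.
\end{proof}

The lemma holds for all sequences of data satisfying its hypotheses, so it can be used uniformly.
For $k\ge1$, all but a fraction $O(1/N)$ of the sites $z$ of a $k$-cell $Q$ are at distance at least $\ell_k/N$ from its boundary.
For these sites we may take $U'=Q^\circ$. If $U=\{|\cdot-z|_\infty<\ell_k\}$, then $\bar\psi^U_R\to1$, and we obtain
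\begin{equation}\label{omega}
\E\avg_{z\in Q}(\psi_z^{Q^\circ})^2\to\Omega_k .
\end{equation}
For $k=0$ this is trivial.

\subsection{Correctors}
We treat potentials ($\sigma=1$) and flows ($\sigma=-1$) together. Let $\LL^{1}=\Z^2$ and $\LL^{-1}=\Z^2+(\frac12,\frac12)$.
Each edge of $\LL^{-1}$ is identified with the edge of $\Z^2$ that it crosses. Thus the gradient of a function on $\LL^{-1}$ is a
divergence free flow on $\Z^2$. For an edge $e=\{i,j\}$ and a cell $R$ we write
\[
c^U_e=\psi^U_i\psi^U_j,\qquad\sk{g}_R=\frac1{|R|}\sum_{e\in E(R)}g_e .
\]

A \emph{corrector} for the $k$-cell $Q=[0,\ell_k)^2$ is an $\cF_{Q^\circ}$-measurable map $\chi:\LL^\sigma\to\R^2$ that vanishes outside $[1,\ell_k-1]^2$.
We call a number $a$ \emph{$(k,\sigma)$-attainable} if there is $J<\infty$ such that, for all large $\beta$, some corrector satisfies
\begin{equation}\label{att}
\sk{|\nabla\chi|^4}_Q\le J\ \text{ a.s.},\qquad
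\E\sk{(c^{Q^\circ})^\sigma|\nabla(\id+\chi)|^2}_Q\le2a .
\end{equation}
Both conditions are convex in $\chi$. They are also invariant under the symmetries of the square, because $c=1$ and $\nabla\chi=0$ on its sides.
So we may average $\chi$ over these symmetries. An invariant quadratic form on $\R^2$ is scalar, and hence we may assume that
\begin{equation}\label{iso}
\E\sk{(c^{Q^\circ})^\sigma|A\nabla(\id+\chi)|^2}_Q\le a|A|^2
\end{equation}
for every deterministic matrix $A$ with two columns.

\begin{lemma}\label{transfer}
Let $a$ be $(k,\sigma)$-attainable. Let $R$ be a $k$-block whose $k$-cells have their interiors in a box $U$, and let $\chi^R$ be the sum of
the correctors of these cells. Then, simultaneously for all matrices $A$,
\[
\sk{(c^U)^\sigma|A\nabla(\id+\chi^R)|^2}_R\le\big(a(\bar\psi^U_R)^{2\sigma}+Z_R\big)|A|^2,\qquad\text{where }\|Z_R\|_4=o(1).
\]
Moreover $\E\avg_{z\in R}(\psi^U_z)^2=\Omega_k\,\E(\bar\psi^U_R)^2+o(1)$. Both statements are uniform in $R$ and $U$.
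\end{lemma}

\begin{proof}
For a $k$-cell $Q\subset R$ and $e\in E(Q)$, put $g_e=(c_e^U)^\sigma-(c_e^{Q^\circ})^\sigma(\bar\psi^U_R)^{2\sigma}$.
For uniformly chosen $e$, this tends to $0$ in probability, by Lemma~\ref{factor} if $k\ge1$ and by \eqref{IR1} if $k=0$.
It is bounded in $L^{19/4}$, so $\E\sk{g^4}_R\to0$. By the first condition in \eqref{att}, replacing $(c^U)^\sigma$ by
$(c^{Q^\circ})^\sigma(\bar\psi^U_R)^{2\sigma}$ changes the energy by at most $C_J\sk{g^2}_R^{1/2}|A|^2$.

After this replacement, the energy is $(\bar\psi^U_R)^{2\sigma}$ times the average of $N^2$ i.i.d.\ quadratic forms in $A$.
Their coefficients are bounded in $L^9$, so the averaged coefficients differ from their means by $o(1)$ in $L^8$.
Now \eqref{iso} gives the first claim. The second follows in the same way from \eqref{omega}.
\end{proof}

\begin{lemma}\label{step}
For $0\le k\le n$ and $\sigma=\pm1$, the number $a_k^\sigma:=\Omega_k^{-\sigma}(1+C\sqrt\delta)$ is $(k,\sigma)$-attainable.
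\end{lemma}

\begin{proof}
At level $0$, the corrector $\chi=0$ attains $1$. Since $n\delta<1$, it suffices to show that if $a$ is attainable at level $k$, then
$a(\Omega_{k+1}/\Omega_k)^{-\sigma}(1+C\delta^{3/2})$ is attainable at level $k+1$.

\emph{The field between the two scales.}
Let $Q=[0,\ell_{k+1})^2$ and $\psi=\psi^{Q^\circ}$. Let $\phi$ be the orthogonal projection of $\psi-1\in\ell^2(\Z^2)$ onto
the frequencies $1/\ell_{k+1}\le|q|\le1/\ell_k$.
Let $\partial_1,\partial_2$ be the forward differences if $\sigma=1$. If $\sigma=-1$, identify $z$ with $z+(\frac12,\frac12)$ and use backward
differences. In both cases these are the gradients on the two edges $\{z,z+e_i\}$. Define a vector field $\Psi$ and a matrix field $F$ by
\[
\Psi_j=\partial_j^*(-\Delta)^{-1}\phi,\qquad F_{ji}=\partial_i\Psi_j .
\]
Since $-\Delta=\sum_i\partial_i\partial_i^*$, Plancherel's identity gives
\begin{equation}\label{planch}
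\operatorname{tr}F=\phi,\qquad\sum_{z\in\Z^2}|F(z)|^2=\sum_{z\in\Z^2}\phi_z^2=\sum_{z\in Q}\phi_z(\psi_z-1).
\end{equation}

All these fields are linear in $\psi-1$. For $z,z'$ in the same $k$-block $R\subset Q$, \eqref{IR2} gives
\begin{gather}
\|\phi_z\|_p+\|F(z)\|_p\le C\sqrt\delta,\qquad\|\Psi(z)\|_p\le C\ell_{k+1}\beta^{-1/2},\label{size}\\
\|F(z)-F(z')\|_p+\|\bar\psi_R-1-\phi_z\|_p\le C\sqrt{\beta^{-1}\log N}=o(1).\label{slow}
\end{gather}
Indeed, the Fourier multipliers in \eqref{slow} are bounded by $1$ below the frequency band, by $C\min\{1,N\ell_k|q|\}$ inside it,
and by $C/(\ell_k|q|)$ above it.

By \eqref{omega}, \eqref{slow} and the second part of Lemma~\ref{transfer}, the limit $v=\lim\E\avg_Q\phi^2$ exists and
\begin{equation}\label{v}
\Omega_{k+1}=\Omega_k(1+v),\qquad v\le C\delta .
\end{equation}
Replacing $\phi_z$ by $\bar\psi_R-1$ in the last sum of \eqref{planch}, we also get
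\begin{equation}\label{Fv}
\E\avg_Q|F|^2\le v+o(1).
\end{equation}

\emph{The new corrector.}
Take a cutoff $\eta$ with values in $[0,1]$ that vanishes outside $[1,\ell_{k+1}-1]^2$, equals $1$ on all but a fraction
$O(\beta^{-1/4})$ of $Q$, and has Lipschitz constant $C\beta^{1/4}/\ell_{k+1}$. Pick a site $z_R$ in each $k$-block $R\subset Q$, and put
\[
A_R=I-2\sigma F(z_R),\qquad\chi'=-2\sigma\eta\Psi+\sum_RA_R\chi^R .
\]
By \eqref{size} and \eqref{slow}, on $E(R)$ we have
\[
\nabla(\id+\chi')=A_R\nabla(\id+\chi^R)+\omega,\qquad\text{where }\E\sk{|\omega|^p}_Q=o(1).
\]
By \eqref{planch}, $\frac12|A_R|^2=1-2\sigma\phi_{z_R}+2|F(z_R)|^2$. Hence Lemma~\ref{transfer} gives
\[
\tfrac12\E\sk{(c^{Q^\circ})^\sigma|\nabla(\id+\chi')|^2}_Q
\le a\,\avg_R\E\Big[\bar\psi_R^{\,2\sigma}\big(1-2\sigma\phi_{z_R}+2|F(z_R)|^2\big)\Big]+o(1).
\]
For $y>0$ we have
\[
y^{2\sigma}=1+2\sigma(y-1)+(2-\sigma)(y-1)^2+O\big(|y-1|^3(1+y^{-2})\big).
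\]
Insert this with $y=\bar\psi_R$, and use \eqref{size}, \eqref{slow} and \eqref{Fv}. The first order terms cancel, and the average over $R$ is at most
\[
1+(2-\sigma)v-4v+2v+C\delta^{3/2}+o(1)=1-\sigma v+C\delta^{3/2}+o(1).
\]
Since $1-\sigma v\le(1+v)^{-\sigma}$, this is the required energy bound, by \eqref{v}.

Finally, $\E\sk{|\nabla\chi'|^4}_Q$ stays bounded. Replace $\chi'$ by $0$ on the event that $\sk{|\nabla\chi'|^4}_Q>J'$.
By Markov's inequality and Cauchy--Schwarz, this raises the mean energy by at most $a\delta^{3/2}$ if $J'$ is large.
So both conditions in \eqref{att} hold.
\end{proof}

By \eqref{var}, the case $\sigma=1$ implies
\begin{equation}\label{nuk}
\limsup\nu(\ell_k)/\beta\le a_k^{1}=(1+C\sqrt\delta)/\Omega_k .
\end{equation}

\subsection{The growth of the moments}

\begin{lemma}\label{lower}
We have $1/\Omega_n\le1-\alpha+C\sqrt\delta$.
\end{lemma}

\begin{proof}
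Let $\GG=\Z^2$. As in Section~\ref{s5}, let $w$ be the total effective weight between $S_{\ell_k}$ and $S_{\ell_{k+1}}$.
Condition on the potential inside $S_{\ell_k}$, and then identify the vertices of $S_{\ell_k}$. By \eqref{markov}, Fact~\ref{f2} and \eqref{one},
\[
\E M_{k+1}^2\ge\E M_k^2\,(1+\E[1/w])\ge\E M_k^2\,(1+1/\E w).
\]

We bound $\E w$ by \eqref{flat}. Let $f(z)$ be $\log(|z|/(2\ell_k))/\log(\ell/2)$, truncated to $[0,1]$.
By symmetry, a linear function of slope $b$ has mean energy $\nu(\ell_k)\ell_k^2b^2$ in a $k$-cell.
Consider a $k$-cell at distance $j\ell_k$ from $0$ that does not meet the two circles of truncation. There $f$ is affine up to a remainder with
Lipschitz constant $C/(j^2\ell_k\log\ell)$. Using \eqref{lip} for the remainders and for the cells that meet the circles, we get
\[
\E w\le\nu(\ell_k)\Big(\frac{2\pi}{\log\ell}+\frac C{\log^2\ell}\Big)\le\frac{a_k^{1}}{\delta}+o(1).
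\]
Thus $\Omega_{k+1}\ge\Omega_k(1+\delta/a_k^{1})$. By the formula for $a_k^1$, this gives
$1/\Omega_{k+1}\le1/\Omega_k-\delta+C\delta^{3/2}$. Now sum over $k$.
\end{proof}

\begin{lemma}\label{upper}
Let $\kappa=1$ for the plane and $\kappa=4$ for the quadrant. For $0\le j\le n$, put
\[
Z_j=\Big(\Gamma_j-\kappa\delta\sum_{k<j}\Omega_kM_k^2\Big)_+ .
\]
Then $\limsup\E Z_j\le C\sqrt\delta$.
\end{lemma}

\begin{proof}
Let $U=\GG\cap\{|z|_\infty<\ell_j\}$. By the remark after \eqref{var} and Thomson's principle,
\[
\Gamma_j\le\frac{M_j^2}{\beta}\sum_e\frac{I_e^2}{c^U_e}
\]
for every unit flow $I$ from $0$ to $\GG\setminus U$.
Let $\vartheta$ be $\kappa/(2\pi)$ times the angle, measured around $0$ for the plane and around $(-\frac12,-\frac12)$ for the quadrant.
Its increments along the edges of $\LL^{-1}$ form such a unit flow.

For each $k<j$, consider the $k$-blocks $R\subset\GG$ contained in $\{N^2\ell_k\le|z|_\infty<\ell_{k+1}\}$.
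Let the row vector $A_R$ be the gradient of $\vartheta$ at the center of $R$. On $E(R)$ we have
$\nabla\vartheta=A_R\nabla\id+O(|A_R|/N)$. Since $|A_R|$ is $\kappa/(2\pi)$ divided by the distance to the origin, up to a factor $1+o(1)$,
\[
\frac1\beta\sum_R|R|\,|A_R|^2\to\kappa\delta\qquad\text{for each }k .
\]
The edges that touch $U$ and belong to none of these blocks have $\sum_e(\nabla_e\vartheta)^2=O(n\log N)=o(\beta)$.

On each block add the divergence free flow $A_R\nabla\chi^R$, using the correctors of Lemma~\ref{step} with $\sigma=-1$.
By Lemma~\ref{transfer}, up to an error that is $o(1)$ in $L^1$,
\[
\Gamma_j\le(1+C\sqrt\delta)\sum_{k<j}\Omega_k\sum_R\frac{|R|\,|A_R|^2}{\beta}\Big(\frac{M_j}{\bar\psi^U_R}\Big)^2 .
\]
Let $R_0=[0,N\ell_k)^2$. By Lemma~\ref{factor}, $M_j-M_k\bar\psi^U_{R_0}\to0$ in probability, and hence in $L^8$.
By \eqref{IR1}, $\|\bar\psi^U_{R_0}-\bar\psi^U_R\|_p\le C\sqrt\delta$. Therefore
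\[
\E\big|(M_j/\bar\psi^U_R)^2-M_k^2\big|\le C\sqrt\delta+o(1),
\]
and the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{flow}]
Take $r=\ell_n$. For large $n$, the bound on $\nu(r)$ follows from \eqref{nuk} and Lemma~\ref{lower}.

On the plane, \eqref{ward} with $q=2$ reads $\E M_j^2=1+\E\Gamma_j$. So Lemma~\ref{upper} gives
\[
\Omega_j\le1+C\sqrt\delta+\delta\sum_{k<j}\Omega_k^2 .
\]
By induction, $\Omega_j$ is at most the value at time $j\delta$ of the solution of $y'=y^2$ with $y(0)=1+C\sqrt\delta$.
Hence $\Omega_j\le2/(1-\alpha)$ for all $j\le n$, if $n$ is large.

Now consider the quadrant. We have $Z_j\le\Gamma_j$. By Lemma~\ref{gehring} and \eqref{ward}, $\Gamma_j$ is bounded in
$L^{(p+\gamma)/2}$, where $\gamma$ and the bound depend only on $\alpha$. Interpolating with Lemma~\ref{upper}, we get
$\|Z_j\|_{p/2}\le1/(2p)$ for all $j$, if first $n$ and then $\beta$ is large.
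By \eqref{ward} with $q=p$ and H\"older's inequality,
\[
\|M_j\|_p^2\le1+2p\|\Gamma_j\|_{p/2}\le2+\frac{16p\,\delta}{1-\alpha}\sum_{k<j}\|M_k\|_p^2 .
\]
The discrete Gronwall inequality gives $m(\ell_n)^2=\|M_n\|_p^2\le2e^{16p/(1-\alpha)}$.
The required size of $n$ depends only on $\alpha$ and $\epsilon$, and not on the sequence of $\beta$'s.
\end{proof}

\section{Putting the pieces together}\label{s8}

\begin{proof}[Proof of Theorem~\ref{th2}]
We first show that $\alpha_*\ge1$. Suppose that $\alpha_*<1$; recall from \eqref{astar} that $\alpha_*>0$.
For every $\alpha\in(0,\alpha_*)$, Theorem~\ref{flow} gives $m(r)\le K$ for large $\beta$, where $K^2=3e^{16p/(1-\alpha_*)}$ does not depend on $\alpha$.
Theorem~\ref{open} then gives $\alpha_*\ge\alpha+\delta_0(K)$. This is false for $\alpha$ close to $\alpha_*$.

\emph{Upper bound.}
Theorem~\ref{flow} now applies to every $\alpha\in(0,1)$. Inserting its $r$ into Theorem~\ref{crit}, we obtain
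\[
\limsup_{\beta\to\infty}\frac{\log\xi(\beta)}\beta\le2\pi\alpha+C(1-\alpha+\epsilon)
\]
with a universal $C$. Let $\epsilon\to0$ and $\alpha\to1$.

\emph{Lower bound.}
Fix $\alpha\in(0,1)$ and let $r=\lceil e^{2\pi\alpha\beta}\rceil$. In the rest of this proof $c$ depends on $\alpha$.
The variable $\psi_0^{T_r}$ has mean $1$ and bounded second moment, so $\E(\psi_0^{T_r})^{1/2}\ge c$.
It is the sum of $\Pi_0^{T_r}(a)$ over $2r$ sites $a$. Hence $\E\,\Pi_0^{T_r}(a)^{1/2}\ge c/r$ for one of them,
and by symmetry we may assume $a_1=r$. For the graph $\Lambda=\{0,\dots,r\}^2$, \eqref{markov} gives
\[
\tau_\Lambda(0,a)\ge\E\,\Pi_0^{T_r}(a)^{1/2}\ge c/r .
\]

Put $b=a+e_1$. Let $V$ consist of the disjoint squares $\Lambda+kb$, $0\le k<n$, and the edges from $a+kb$ to $(k+1)b$.
By the cut vertex rule,
\[
\tau_V(0,nb)=\big(\tau_\Lambda(0,a)\,\E X_\beta^{1/2}\big)^n\ge(c/r)^n .
\]
Since $|nb|_\infty=n(r+1)$ and $n$ is arbitrary, $\xi(\beta)\ge r/\log(r/c)$.
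So $\liminf\beta^{-1}\log\xi(\beta)\ge2\pi\alpha$, and we let $\alpha\to1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor1}]
Work on $V\cup\{\rho\}$. Given $t$, the field $s$ is centered Gaussian with covariance $D(t)^{-1}$.
Since $D(t)=\diag(e^t)H_{VV}\diag(e^t)$, the two-point function equals $\E G^V(x,y)$.

Let $U=V\setminus\{y\}$ and $P=\Pi^U_x(y)$. Then $G^V(x,y)=P\,G^V(y,y)$, and
\[
w:=W^U_{y\rho}\ge\varepsilon_y+\varepsilon_xP\ge2\sqrt{\varepsilon_x\varepsilon_yP}.
\]
By \eqref{one}, $\E G^V(x,y)=\E[P/w]\le\E P^{1/2}/(2\sqrt{\varepsilon_x\varepsilon_y})$.

By Fact~\ref{f1}(a) and \eqref{A1}, $B_V$ has the law of the potential of the graph without $\rho$, plus independent
variables $\varepsilon_iX_{\varepsilon_i}\ge0$ at the sites with $\varepsilon_i>0$.
Since $P$ decreases in $B$, we get $\E P^{1/2}\le\tau_V(x,y)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor2}]
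We follow the standard argument of \cite{ST15,DMR14}. Constants may depend on the weights.
In a finite box, the process is a mixture of random walks with conductances $c_{ij}=W_{ij}\psi_i\psi_j$, where $\psi$ is pinned at $0$.
For LERRW the weights are i.i.d.\ Gamma.

We have $\E\psi_x=1$. By Fact~\ref{f2}, $\E[\psi_x^{-1}|W]\le\prod_e(1+1/W_e)$, with the product over a path from $0$ to $x$.
So the variables $\log c_{ij}$ are tight as the box grows. The probability of a finite path is a bounded continuous function of finitely
many of them. Hence any subsequential limit is a mixing measure for the process on $\Z^2$.

Let $c_v=\sum_jc_{vj}$. Theorem~\ref{th1}, H\"older's inequality and Fatou's lemma give $\E c_v^{1/8}\le Ce^{-c|v|}$.
Thus $\sum_vc_v<\infty$ almost surely, which is positive recurrence.

For an edge $e$ at $0$ and small $q\in(0,\frac18]$, we have $\E c_0^{-q}\le\E(W_e^{-1}+W_e^{-2})^q<\infty$. By reversibility,
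\[
\PP(Y_n=v)\le\E\min\{1,c_v/c_0\}\le(\E c_v^q)^{1/2}(\E c_0^{-q})^{1/2}\le Ce^{-c|v|}.
\]
The last claim follows from the Borel--Cantelli lemma.
\end{proof}

\appendix
\section{Inverse Gaussian variables}

For $w>0$, the variable $X_w$ has density $\sqrt{w/(2\pi x^3)}\,e^{-w(x-1)^2/(2x)}$ on $(0,\infty)$. For $\lambda\ge0$,
\begin{equation}\label{A1}
\E e^{-\lambda X_w}=e^{w-\sqrt{w^2+2\lambda w}},\qquad
\E e^{-\lambda w/(2X_w)}=\frac{e^{-w(\sqrt{1+\lambda}-1)}}{\sqrt{1+\lambda}} .
\end{equation}
Its moments are $\E X_w^q=K_{q-1/2}(w)/K_{1/2}(w)$, where $K_\cdot$ is the modified Bessel function.
The symmetry, the recursion and the asymptotics of these functions give
\begin{equation}\label{A2}
\begin{gathered}
\E X_w^{1-q}=\E X_w^q=\E X_w^{q-2}+\frac{2q-3}{w}\,\E X_w^{q-1},\\
c_q(1+w^{1-q})\le\E X_w^q\le C_q(1+w^{1-q})\qquad(q\ge1),
\end{gathered}
\end{equation}
and
\begin{equation}\label{A3}
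\E X_w^{1/2}\le\min\{1,Cw^{1/3}\}.
\end{equation}
For $w\ge1$, $b\ge1$ and $p=20$,
\begin{equation}\label{A4}
\|X_w-1\|_p\le Cw^{-1/2},\qquad\E[X_w^p\,|\,X_w>b]\le Cb^p .
\end{equation}
The first bound holds because $w(X_w-1)^2/X_w$ has the law $\chi_1^2$. For the second, note that the logarithmic derivative of
the density is at most $-3/8$ on $[2,\infty)$. Hence $\PP(X_w>x+z)\le e^{-3z/8}\,\PP(X_w>x)$ for $x\ge2$ and $z\ge0$.

\end{document}
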